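\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\e}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\low}{\mathrm{low}}
\newcommand{\high}{\mathrm{high}}

\title[Congruence counting in the optimal range]{Congruence counting for Schottky semigroups in $\SL_2(\Z)$: the optimal range for almost all moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\G$ be a Schottky semigroup or a continued fractions semigroup in $\SL_2(\Z)$, with limit set of dimension $\delta$. Magee, Oh and Winter showed that the number of elements of $\G$ of norm less than $R$ in a residue class modulo $q$ is
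\[
c_\G\frac{R^{2\delta}}{\#\SL_2(\Z/q\Z)}\bigl(1+O(R^{-\eta})\bigr),
\]
provided that $q$ has no small prime factors and is less than a small power of $R$ depending on $\G$. For almost all $q$ without small prime factors, we prove this formula for every class as soon as $R^{2\delta}\ge q^{12+\e}$, and for almost every class as soon as $R^{2\delta}\ge q^{3+\e}$. The exponent $3$ is best possible. For Schottky groups of any dimension and almost all prime levels we also obtain the explicit spectral gap $\delta/12-\e$ at bounded frequencies. The proofs rest on a sharp mean value bound over the moduli, which we prove by the polynomial method.
\end{abstract}

\maketitle

\section{Introduction}

Let $g_1,\dots,g_t\in\SL_2(\Z)$, $t\ge2$. Suppose that there are $2t$ pairwise disjoint compact intervals $I_i,J_i\subset\R$ such that the M\"obius map $g_i$ carries the complement of $J_i$ in $\R\cup\{\infty\}$ onto the interior of $I_i$. The semigroup generated by the $g_i$ and the inverses of any number of them is a \emph{Schottky semigroup}; Schottky groups are a special case. If $\mathcal A$ is a finite set of two or more positive integers, the matrices
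\[
\begin{pmatrix}0&1\\1&a\end{pmatrix}\begin{pmatrix}0&1\\1&a'\end{pmatrix},\qquad a,a'\in\mathcal A,
\]
generate a \emph{continued fractions semigroup}. In this paper $\G$ is a semigroup of either kind, with the identity $e$ adjoined, and $\delta\in(0,1)$ is the Hausdorff dimension of its limit set.

Let $B_R$ be the set of matrices of Frobenius norm $\|\g\|<R$, put $G_q=\SL_2(\Z/q\Z)$, and write
\[
N(R;q,\xi):=\#\{\g\in\G\cap B_R:\ \g\equiv\xi \bmod q\},\qquad \xi\in G_q.
\]
For $\xi=e$ this counts the congruence subsemigroup $\G(q)$. Magee, Oh and Winter \cite[Theorems 1, 2 and 11]{MOW} proved that there are $Q_0\in\mathbf N$ and $c_\G,C,\e_0>0$ such that
\begin{equation}\label{eq:MOW}
N(R;q,\xi)=c_\G\frac{R^{2\delta}}{|G_q|}+O\bigl(q^CR^{2\delta-\e_0}\bigr)
\qquad\text{for }(q,Q_0)=1,\ \xi\in G_q.
\end{equation}
We enlarge $Q_0$ so that $6\mid Q_0$.

The main term of \eqref{eq:MOW} dominates only when $q$ is below a small power of $R$. This power depends on $\G$, in particular through the expansion constants of \cite{BV}. On the other hand, $\G\cap B_R$ has about $R^{2\delta}$ elements and $G_q$ has about $q^3$, so equidistribution is conceivable until $q^3$ reaches $R^{2\delta}$. We prove that it does hold up to this barrier for almost all $q$.

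Call a set of positive integers \emph{sparse} if, for some $c>0$, it has $O(Q^{1-c})$ elements up to $Q$. Here is the main result in its simplest form; Theorem \ref{thm:elaborate} says more.

\begin{thm}\label{thm:main}
For every $\e>0$ there are $\eta>0$ and a sparse set $\mathcal E$ such that, for $q\notin\mathcal E$ with $(q,Q_0)=1$, the formula
\[
N(R;q,\xi)=c_\G\frac{R^{2\delta}}{|G_q|}\bigl(1+O(R^{-\eta})\bigr)
\]
holds
\begin{enumerate}
\item for every $\xi\in G_q$, and so for $\#\,\G(q)\cap B_R$, if $R^{2\delta}\ge q^{12+\e}$;
\item for all but $O(R^{-\eta}|G_q|)$ classes $\xi\in G_q$, if $R^{2\delta}\ge q^{3+\e}$.
\end{enumerate}
\end{thm}

For prime moduli and smooth weights, both exponents in the error term can be made explicit.

\begin{thm}\label{thm:explicit}
Let $\e>0$. The following holds for all primes $p$ outside a sparse set. Let $A\ge12$, and let $\psi$ be a smooth function on $M_2(\R)$ supported in the unit ball. If $p^{12}\le R^{2\delta}\le p^A$, then for every $\xi\in G_p$,
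\[
\sum_{\substack{\g\in\G\\ \g\equiv\xi\bmod p}}\psi(\g/R)=\frac1{|G_p|}\sum_{\g\in\G}\psi(\g/R)+O_{A,\psi}\bigl(p^{-2}R^{2\delta-\delta/6+\e}\bigr).
\]
\end{thm}

When $\G$ is a group, this saving has a spectral counterpart. A resonance of $\G(p)\backslash\HH$ is \emph{new} if its multiplicity is larger than its multiplicity for $\G\backslash\HH$.

\begin{thm}\label{thm:gap}
Let $\G$ be a Schottky group and $\e>0$. There is $\eta>0$ such that, for all primes $p$ outside a sparse set, $\G(p)\backslash\HH$ has no new resonance $s$ with
\[
\Re s\ge\tfrac{11}{12}\delta+\e,\qquad |\Im s|\le\eta\log p.
\]
\end{thm}

\noindent{\bf Remark}
\begin{enumerate}
\item The exponent $3$ in Theorem \ref{thm:main} is optimal, since almost all classes are empty when $R^{2\delta}\le q^{3-\e}$. The theorem shows that, for almost all $q$ coprime to $Q_0$, almost every element of $G_q$ lifts to an element of $\G$ of norm at most $q^{3/(2\delta)+\e}$. For the lattice $\SL_2(\Z)$, where $\delta=1$, this is Sarnak's optimal lifting theorem \cite{SARNAK}, which holds for all $q$.

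\item The estimate \eqref{eq:MOW} built on \cite{BGS,OW}. Sarkar extended it, and the underlying spectral gap, to higher dimensions \cite{SARKAR1,SARKAR2}, again with unspecified exponents. Explicit gaps are known for groups of large dimension. Gamburd \cite{GAMBURD} treats $\delta>5/6$. For $\delta>4/5$, Calder\'on and Magee \cite{CM} exclude new resonances in $\Re s>\delta/6+2/3+\e$ at all levels without small prime factors. Theorem \ref{thm:gap} holds for every $\delta>0$, and its gap is the larger one when $\delta<8/9$. Under GRH and for $\delta>3/4$, Soares \cite{SOARES} reaches $5\delta/6+\e$ for the smaller covers $\G_0(p)\backslash\HH$ and almost all $p$.

\item Discarding a few primes in order to import information from characteristic zero is an idea of Breuillard and Gamburd \cite{BrG}, developed by Becker and Breuillard \cite{BB2}. They obtain expansion that is uniform in the generators, with a small gap coming from product theorems.

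\item We do not prove that $\mathcal E$ can be taken to be empty, and we do not expect the exponent $12$ to be optimal. For $q\in\mathcal E$ we have nothing beyond \eqref{eq:MOW}, which is also our input for the small divisors of $q$.
\end{enumerate}

\medskip
\noindent{\bf Overview of the proofs:}
For a finitely supported measure $\mu$ on $\SL_2(\Z)$, let $\|\mu\|_\op$ be its norm as a convolution operator on $\ell^2(\SL_2(\Z))$, and put
\[
E_\mu(q):=\sum_{\xi\in G_q}\mu\{\g:\g\equiv\xi\bmod q\}^{4/3}.
\]
If $\mu$ is a probability measure then $E_\mu(q)\ge|G_q|^{-1/3}\ge1/q$, and the first inequality is an equality when $\mu$ is uniform modulo $q$. All our results are deduced from the next theorem, in which $\sum^\flat$ is a sum over square-free integers.

\begin{thm}[Mean value bound]\label{thm:mean}
Let $n\ge2$, and let $\nu_1,\dots,\nu_n$ be finitely supported probability measures on $\SL_2(\Z)$ with $\|\nu_i\|_\op\le\lambda\le1$. Suppose that $\mu=\nu_1*\dots*\nu_n$ is supported in $B_R$. Then for $Q\ge1$ and $\e>0$,
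\[
\sideset{}{^\flat}\sum_{q\le Q}E_\mu(q)\ll_{n,\e}(QR)^\e\bigl(1+Q\lambda^{2(n-2)/3}\bigr).
\]
\end{thm}

Its proof uses neither sum-product estimates nor automorphic forms, and has two halves. In Section \ref{sec:sieve} we show that a measure which is badly distributed modulo many primes gives large mass to a hypersurface of controlled degree. This is a three-dimensional form of Gallagher's larger sieve \cite{GALLAGHER}. The use of Siegel's lemma for this purpose is due to Walsh \cite{WALSH}. Prescribing a different multiplicity at each residue class is familiar from list decoding \cite{GSS}; compare also the determinant method of \cite{SALBERGER}.

In Section \ref{sec:zero} we show that $\mu$ gives little mass to such a hypersurface. This is a zero estimate in the spirit of Masser and W\"ustholz \cite{MW}. Spectral gaps of quasi-regular representations were used for escape from subvarieties in \cite{BB1}. We need the sharp dependence on the degree, because our degrees are powers of $R$.

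Sections \ref{sec:words} and \ref{sec:counting} derive the counting theorems from Theorem \ref{thm:mean}. For most $q$, a ball with $q^3$ elements is flat in $L^{4/3}(G_q)$. Two such factors are flat in $L^2$ and four in $L^\infty$, which explains the exponent $12$. The multiplicity argument of Sarnak and Xue \cite{SX}, applied to one more short factor, turns flatness into equidistribution.

Implied constants may depend on $\G$ and $\e$ throughout.

\section{Words and norm balls}\label{sec:words}

\subsection{Factoring a ball}
Write $X_S=\G\cap B_S$. By \eqref{eq:MOW} with $q=1$, we have $|X_S|\asymp S^{2\delta}$ for $S\ge2$.

Each element of $\G$ is represented by exactly one \emph{admissible} word in the generators, that is, a word in which no letter is followed by its inverse \cite[\S2.1]{MOW}. The empty word represents $e$. There is $c>0$ such that, whenever the concatenation $uv$ is admissible,
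\begin{equation}\label{eq:quasi}
c\|u\|\|v\|\le\|uv\|\le\|u\|\|v\|,
\end{equation}
and the word of $\g$ has length $O(\log\|\g\|)$. In the Schottky case this follows from $\|\g\|^2=2\cosh d(i,\g i)$, since reduced words trace uniform quasi-geodesics in $\HH$. In the continued fractions case the generators have positive integer entries. Hence the four entries of a nonempty word are comparable, and they grow exponentially with its length.

The group $\SL_2(\Z)$ is virtually free, so it has the rapid decay property \cite{HAAGERUP,JOLISSAINT}: a function $f$ supported on elements of word length at most $\ell$ has $\|f\|_\op\ll(1+\ell)^{O(1)}\|f\|_{\ell^2}$. The uniform probability measure $\nu$ on $X_S$, $S\ge2$, therefore satisfies
\begin{equation}\label{eq:RD}
\|\nu\|_\op\ll S^{-\delta}(\log 2S)^{O(1)}.
\end{equation}

\begin{lem}\label{lem:factor}
There are constants $2\le C_1\le C_2\le\cdots$ with the following property. Let $m\ge2$ and $R=R_1\cdots R_m$ with all $R_i\ge1$. There is a map
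\begin{equation}\label{eq:box}
\mathbf u=(u_1,\dots,u_m):X_{2R}\to X_{C_1R_1}\times\dots\times X_{C_1R_{m-1}}\times X_{C_mR_m}
\end{equation}
with $\g=u_1(\g)\cdots u_m(\g)$.

Moreover, let $\psi$ be a smooth function on $M_2(\R)$ that vanishes for $\|x\|\ge2$. Define $\Phi$ on $\G^m$ to be $\psi(\g/R)$ at $\mathbf u(\g)$, and $0$ off the image of $\mathbf u$. Then
\[
\Phi=\sum_\iota c_\iota\, f_{\iota,1}\otimes\dots\otimes f_{\iota,m},\qquad \sum_\iota|c_\iota|\ll_m\|\psi\|_{C^{4m+1}},
\]
where $|f_{\iota,i}|\le1$ and $f_{\iota,i}$ is supported in the $i$-th factor of \eqref{eq:box}. In particular, the function $\Psi(\g)=\psi(\g/R)\one_\G(\g)$ equals $\sum_\iota c_\iota\, f_{\iota,1}*\dots*f_{\iota,m}$.
\end{lem}

\begin{proof}
Call an admissible word \emph{$S$-minimal} if it has norm at least $S$ and no proper prefix does. Call it \emph{$S$-short} if all its prefixes, including itself, have norm less than $S$. In both cases its norm is less than $C_1S$, where $C_1$ is twice the largest norm of a generator.

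Given $\g\in\G$, let $u_1$ be its $R_1$-minimal prefix, or all of $\g$ if there is none. Remove $u_1$, repeat with $R_2,\dots,R_{m-1}$, and let $u_m$ be what remains. If $u_m\ne e$, then all earlier factors are minimal, and \eqref{eq:quasi} gives $\|u_m\|\le c^{1-m}\|\g\|R_m/R$. This proves \eqref{eq:box}.

A tuple of admissible words arises from some $\g\in\G$ exactly when three conditions hold: its concatenation is admissible, each $u_i$ with $i<m$ is $R_i$-minimal or $R_i$-short, and all factors after a short one are empty. These conditions involve only the first and last letters of each $u_i$, and whether it is empty, minimal or short. So the set $\mathcal U$ of such tuples in the product \eqref{eq:box} is a disjoint union of $O_m(1)$ product sets. We have
\[
\Phi(u_1,\dots,u_m)=\one_{\mathcal U}(u_1,\dots,u_m)\,\psi\Bigl(\frac{u_1}{R_1}\cdots\frac{u_m}{R_m}\Bigr).
\]
Multiply $\psi(x_1\cdots x_m)$ by a fixed smooth cutoff that equals $1$ when all $\|x_i\|\le C_m$, and expand the result in a Fourier series on a large torus of dimension $4m$. The absolute values of the coefficients have sum $O_m(\|\psi\|_{C^{4m+1}})$, and every character is a product of unimodular functions of the $x_i$.
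\end{proof}

\begin{coro}\label{cor:ball}
For $R\ge2$, $Q\ge1$ and $\e>0$,
\[
\sideset{}{^\flat}\sum_{q\le Q}\ \sum_{\xi\in G_q}N(R;q,\xi)^{4/3}\ll(QR)^\e\bigl(R^{8\delta/3}+QR^{2\delta}\bigr).
\]
\end{coro}

\begin{proof}[Proof, given Theorem \ref{thm:mean}]
Let $\nu$ be uniform on $X_{C_nR^{1/n}}$. By \eqref{eq:box} we have $\one_{X_R}\ll_nR^{2\delta}\nu^{*n}$, and $\nu^{*n}$ is supported in a ball of radius $O_n(R)$. If $n$ is large in terms of $\e$, then \eqref{eq:RD} gives $\|\nu\|_\op^{2(n-2)/3}\ll R^{-2\delta/3+\e/2}$. Apply Theorem \ref{thm:mean} with $\e/2$.
\end{proof}

This bound is sharp apart from the factor $(QR)^\e$, since $q=1$ contributes $|X_R|^{4/3}$ and every $q$ contributes at least $|X_R|$.

\subsection{Functions on $G_q$}
Norms $\|\cdot\|_r$ and convolutions on $G_q$ are taken with respect to the uniform probability measure. For a finitely supported function $f$ on $\SL_2(\Z)$ and a unitary representation $\pi$ of $G_q$, put
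\[
f_q(\xi)=|G_q|\sum_{\g\equiv\xi\bmod q}f(\g),\qquad \pi(f)=\sum_\g f(\g)\pi(\g),\qquad f^*(\g)=\overline{f(\g^{-1})}.
\]
Then $(f*g)_q=f_q*g_q$ and $\|f_q\|_1\le\sum|f|$. Plancherel's formula reads
\[
\|f_q\|_2^2=\sum_{\pi\text{ irreducible}}\dim\pi\,\|\pi(f)\|_{\mathrm{HS}}^2.
\]
For a measure $\mu$ we have
\begin{equation}\label{eq:E}
\|\mu_q\|_{4/3}^{4/3}\le qE_\mu(q),\qquad E_\mu(q)\le E_\mu(d)\quad\text{if }d\mid q.
\end{equation}

\section{Counting}\label{sec:counting}

In this section we assume Theorem \ref{thm:mean}. Define the relative error
\[
\mathcal D_{R,q}(\xi):=\frac{|G_q|\,N(R;q,\xi)}{c_\G R^{2\delta}}-1.
\]

\begin{thm}[Main theorem, full form]\label{thm:elaborate}
For every $\e>0$ there are $\eta>0$ and a sparse set $\mathcal E$ such that the following hold for $q\notin\mathcal E$ with $(q,Q_0)=1$.
\begin{enumerate}
\item If $R^{2\delta}\ge q^{3+\e}$, then $\|\mathcal D_{R,q}\|_{4/3}\ll R^{-\eta}$.
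\item If $R^{2\delta}\ge q^{6+\e}$, then $\|\mathcal D_{R,q}\|_2\ll R^{-\eta}$, and $\mathcal D_{R,q}(\xi)\ge-O(R^{-\eta})$ for every $\xi$.
\item If $R^{2\delta}\ge q^{12+\e}$, then $\|\mathcal D_{R,q}\|_\infty\ll R^{-\eta}$.
\end{enumerate}
\end{thm}

Theorem \ref{thm:main} follows, with $\eta/2$ in place of $\eta$, by Markov's inequality.

\subsection{Good moduli}
Fix an integer $k\ge2$ and $\sigma\in(0,1)$; implied constants may depend on them. Let $Q$ be a large power of $2$, and define $R_*$ and $T$ by
\[
R_*^{2\delta}=Q^3,\qquad T^{2\delta}=Q^{3/(2k-2)}.
\]
Let $\alpha$ and $\nu$ be the uniform probability measures on $X_{R_*}$ and $X_{C_1T}$, and let $\beta=(\nu^**\nu)^{*k}$. Write $q=q_1q_2$, where $q_1$ is the product of the primes that divide $q$ exactly once. We call $q\in(Q/2,Q]$ \emph{good} if
\[
q_2\le Q^\sigma\qquad\text{and}\qquad E_\alpha(q_1)+E_\beta(q_1)\le Q^{\sigma-1}.
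\]

\begin{lem}\label{lem:good}
All but $O(Q^{1-\sigma/3})$ integers $q\in(Q/2,Q]$ are good. If $q$ is good and $S\ge1$, then
\begin{equation}\label{eq:flat}
\|(\one_{X_S})_q\|_{4/3}\ll Q^\sigma\max(S^{2\delta},Q^3),\qquad
\|(\one_{X_S})_q\|_2\ll Q^{2\sigma}\max(S^{2\delta},Q^6).
\end{equation}
If moreover $|f|\le\one_{X_{C_1T}}$ and $\pi$ is an irreducible representation of $G_q$, then
\begin{equation}\label{eq:gain}
\|\pi(f)\|\ll T^{2\delta}\bigl(Q^{4\sigma}/\dim\pi\bigr)^{1/(8k)}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:RD} and the choice of $T$, we have $Q\|\nu\|_\op^{2(2k-2)/3}\le Q^{o(1)}$. So Corollary \ref{cor:ball} and Theorem \ref{thm:mean} with $n=2k$ give
\[
\sideset{}{^\flat}\sum_{d\le Q}\bigl(E_\alpha(d)+E_\beta(d)\bigr)\le Q^{o(1)}.
\]
There are $O(x^{1/2})$ square-full integers up to $x$. Hence $O(Q^{1-\sigma/2})$ integers $q\le Q$ have $q_2>Q^\sigma$. For the other $q$ that are not good, there are $O(Q^{\sigma/2})$ choices of $q_2$ and at most $Q^{1-\sigma+o(1)}$ choices of $q_1$. This proves the first claim.

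Let $q$ be good. By \eqref{eq:E}, both $\|\alpha_q\|_{4/3}$ and $\|\beta_q\|_{4/3}$ are at most $Q^\sigma$. This gives the first bound in \eqref{eq:flat} for $S\le R_*$. For $S>R_*$ it follows from
\[
\one_{X_S}\le\one_{X_{R_*}}*\one_{X_{C_1C_2S/R_*}},
\]
which is a case of \eqref{eq:box}. The second bound follows from the first, from $X_S\subset X_{C_2\sqrt S}\,X_{C_2\sqrt S}$, and from Young's inequality $\|g*h\|_2\le\|g\|_{4/3}\|h\|_{4/3}$.

Finally let $b=f/|X_{C_1T}|$ and $h=(b^**b)^{*2k}$. Then $|h|\le\beta*\beta$ and $\|\pi(h)\|=\|\pi(b)\|^{4k}$. By Plancherel's formula and Young's inequality,
\[
\dim\pi\,\|\pi(b)\|^{8k}\le\|h_q\|_2^2\le\|\beta_q*\beta_q\|_2^2\le Q^{4\sigma}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:elaborate}}
By \eqref{eq:MOW} there is $\kappa\in(0,1)$ such that, uniformly on $G_d$,
\begin{equation}\label{eq:small}
(\one_{X_S})_d=c_\G S^{2\delta}\bigl(1+O(S^{-\kappa})\bigr)\qquad\text{if }d\le S^\kappa,\ (d,Q_0)=1.
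\end{equation}
Choose $k$ with $3/(2k-2)\le\e/2$, and put $\sigma=\kappa/(2000k)$. Let $\mathcal E$ be the set of moduli that are not good. It is sparse by Lemma \ref{lem:good}.

Let $q\in(Q/2,Q]$ be good and coprime to $Q_0$. Let $(j,r)$ be one of $(1,4/3)$, $(2,2)$, $(4,\infty)$, and suppose that $R^{2\delta}\ge q^{3j+\e}$. If $q\le R^\kappa$, then \eqref{eq:small} applies. We may thus assume that $q>R^\kappa$, and also that $Q$ is large, since otherwise $R$ is bounded. It is then enough to prove the estimates with $Q^{-\sigma}$ in place of $R^{-\eta}$. Note that
\[
(R/T)^{2\delta}\ge Q^{3j}\qquad\text{and}\qquad R\ge2Q.
\]

Put $\Delta=Q^{-2\sigma}$ and choose smooth functions $\psi^\pm$ with
\[
\one_{\|x\|<1-\Delta}\le\psi^-\le\one_{\|x\|<1}\le\psi^+\le\one_{\|x\|<1+\Delta},\qquad\|\psi^\pm\|_{C^{13}}\ll\Delta^{-13}=Q^{26\sigma}.
\]
The corresponding functions of Lemma \ref{lem:factor} satisfy $\Psi^-\le\one_{X_R}\le\Psi^+$. The three norm bounds will follow once we show, for $\Psi=\Psi^\pm$, that
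\begin{equation}\label{eq:goal}
\|\Psi_q-c_\G R^{2\delta}\|_r\ll Q^{-\sigma}R^{2\delta}.
\end{equation}

The \emph{level} of an irreducible representation of $G_q$ is the least $d\mid q$ such that it factors through $G_d$. Let $\Pi_\low$ be the orthogonal projection of $L^2(G_q)$ onto the isotypic components of level at most $Q^\kappa$, and let $\Pi_\high=1-\Pi_\low$. Both commute with convolution on either side.

\medskip
\noindent{\bf Low levels.}
For $d\mid q$, let $A_d$ be the operator that averages over the kernel of $G_q\to G_d$. It projects onto the components of level dividing $d$, and it sends $\Psi_q$ to the pullback of $\Psi_d$. By M\"obius inversion, $\Pi_\low$ is a signed sum of at most $\tau(q)^2\ll Q^\sigma$ operators $A_d$ with $d\le Q^\kappa$, where $\tau$ is the divisor function. For these $d$, \eqref{eq:small} at the radii $(1\pm\Delta)R$ gives $\Psi_d=c_\G R^{2\delta}(1+O(\Delta))$. Since $\Pi_\low$ fixes constants,
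\begin{equation}\label{eq:low}
\|\Pi_\low\Psi_q-c_\G R^{2\delta}\|_\infty\ll Q^{-\sigma}R^{2\delta}.
\end{equation}

\medskip
\noindent{\bf High levels.}
Let $\pi$ have level $d>Q^\kappa$. It is a tensor product over the primes dividing $q$. For $p\mid(d,q_1)$, the factor at $p$ is a nontrivial representation of $G_p$, so its dimension is at least $(p-1)/2\ge p^{1/3}$; recall that $p\ge5$. Hence
\[
\dim\pi\ge(d/q_2)^{1/3}\ge Q^{(\kappa-\sigma)/3}\ge Q^{4\sigma+\kappa/4}.
\]
For $|f|\le\one_{X_{C_1T}}$, consider the operator $\mathcal T_fh=\Pi_\high(f_q*h)$. We bound it on $L^2$ by \eqref{eq:gain}, noting that $\kappa/(32k)\ge62\sigma$. Its norm on $L^1$ is $O(Q^\sigma T^{2\delta})$, by the description of $\Pi_\low$ above. With the Riesz--Thorin theorem we obtain
\begin{equation}\label{eq:T}
\|\mathcal T_f\|_{L^2\to L^2}\ll Q^{-62\sigma}T^{2\delta},\qquad
\|\mathcal T_f\|_{L^{4/3}\to L^{4/3}}\ll Q^{-30\sigma}T^{2\delta}.
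\end{equation}

Apply Lemma \ref{lem:factor} with $m=3$ and $R_2=T$. It expresses $\Pi_\high\Psi_q$ as a combination of functions
\[
F=(f_1)_q*\mathcal T_{f_2}(f_3)_q,
\]
with coefficients of total size $O(Q^{26\sigma})$. For $j=1,2$ take $R_1=1$ and $R_3=R/T$. Then \eqref{eq:flat} and \eqref{eq:T} give
\[
\|F\|_r\le\|(f_1)_q\|_1\,\|\mathcal T_{f_2}\|_{L^r\to L^r}\,\|(f_3)_q\|_r\ll Q^{-29\sigma}R^{2\delta}.
\]
For $j=4$ take $R_1=R_3=(R/T)^{1/2}$, so that $R_1^{2\delta}\ge Q^6$. Then
\begin{equation}\label{eq:sup}
\|F\|_\infty\le\|(f_1)_q\|_2\,\|\mathcal T_{f_2}\|_{L^2\to L^2}\,\|(f_3)_q\|_2,
\end{equation}
and this is $O(Q^{-58\sigma}R^{2\delta})$. In all three cases $\|\Pi_\high\Psi_q\|_r\ll Q^{-\sigma}R^{2\delta}$. Together with \eqref{eq:low}, this proves \eqref{eq:goal}.

\medskip
\noindent{\bf The lower bound in (2).}
Let $j=2$, take $R_1=R_3=(R/T)^{1/2}$, and put $S=C_3R_1$. Then $S^{2\delta}\ge Q^3$, and in particular $S\ge Q$. Let $H$ be the set of $u\in X_S$ at whose residue class $(\one_{X_S})_q$ exceeds $Q^{10\sigma}S^{2\delta}$. By \eqref{eq:flat},
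\[
|H|\le(Q^{10\sigma}S^{2\delta})^{-1/3}\|(\one_{X_S})_q\|_{4/3}^{4/3}\ll\Delta S^{2\delta}.
\]
Take the function $\Phi$ of Lemma \ref{lem:factor} for $\psi^-$, set it to zero wherever $u_1\in H$ or $u_3\in H$, and let $\Psi'$ be its image under multiplication. Then
\[
0\le\Psi^--\Psi'\le\one_H*\one_{X_{C_1T}}*\one_{X_S}+\one_{X_S}*\one_{X_{C_1T}}*\one_H.
\]
By \eqref{eq:small}, $(\Psi^--\Psi')_d\ll\Delta R^{2\delta}$ for the divisors $d\le Q^\kappa$ of $q$. So \eqref{eq:low} holds for $\Psi'$ as well.

In the expansion of $\Psi'$, the functions $f_1$ and $f_3$ vanish on $H$. Thus $\|(f_i)_q\|_2^2\le\|(f_i)_q\|_\infty\|(f_i)_q\|_1\ll Q^{10\sigma}S^{4\delta}$ for $i=1,3$, and \eqref{eq:sup} gives
\[
\|\Pi_\high\Psi'_q\|_\infty\ll Q^{(26+10-62)\sigma}R^{2\delta}.
\]
We conclude that $(\one_{X_R})_q\ge\Psi'_q\ge c_\G R^{2\delta}(1-O(Q^{-\sigma}))$ everywhere. \qed

\subsection{Prime moduli}
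We now take $k$ large and $\sigma$ small in terms of $\e$, so that
\[
\theta:=\tfrac1{12}(1-4\sigma)(1-1/k)
\]
is close to $1/12$. Let $p\in(Q/2,Q]$ be a large good prime. Every nontrivial irreducible representation $\pi$ of $G_p$ has dimension at least $(p-1)/2$, so \eqref{eq:gain} becomes
\begin{equation}\label{eq:prime}
\|\pi(f)\|\ll T^{2\delta(1-\theta)}\qquad\text{whenever }|f|\le\one_{X_{C_1T}}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
Let $m\ge2$ be the largest integer with $T^{m-2}\le Rp^{-6/\delta}$. It is bounded in terms of $A$ and $k$. Apply Lemma \ref{lem:factor} with $R_1=p^{3/\delta}$ and $R_2=\dots=R_{m-1}=T$, so that $R_m\ge p^{3/\delta}$. As in \eqref{eq:sup}, bound the two outer factors in $L^2$ by \eqref{eq:flat}, and the others by \eqref{eq:prime} on the complement of the constants. This gives
\[
\Bigl\|\Psi_p-\sum_\g\Psi(\g)\Bigr\|_\infty\ll_{A,\psi}Q^{4\sigma}R^{2\delta}T^{-2\delta\theta(m-2)}\le Q^{4\sigma}T^{2\delta}\,p\,R^{2\delta(1-\theta)},
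\]
where we used $T^{2\delta(m-1)}>R^{2\delta}p^{-12}$ and $12\theta\le1$. Since $Q\le R$, the right side is at most $pR^{2\delta-\delta/6+\e}$ for suitable $k$ and $\sigma$. Divide by $|G_p|\asymp p^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $\Omega\subset\C$ be the union of the open discs with diameters $I_i$ and $J_i$. For large $p$ we have $\G/\G(p)=G_p$. We use the description of resonances by twisted transfer operators; see \cite{JNS} or \cite[\S2]{SOARES}. If $s$ is a new resonance with $\Re s>0$, then $\Re s\le\delta$, and there are a nontrivial irreducible representation $(\pi,V)$ of $G_p$ and a nonzero holomorphic $F:\Omega\to V$ with
\[
F(z)=\sum_g g'(z)^s\pi(g)^{-1}F(gz).
\]
Here $g$ runs over the $g_i^{\pm1}$, omitting the one whose pole lies in the same disc as $z$. The equation extends $F$ holomorphically to a neighborhood of $\overline\Omega$.

Iterate the equation, stopping each word when its norm first reaches $T$. We get the same identity with a sum over words $\g$ with $T\le\|\g\|<C_1T$. The points $\g z$ lie in a fixed compact subset of $\Omega$, and $|\g'(z)^s|\ll e^{O(|\Im s|)}T^{-2\Re s}$ by the standard distortion bounds \cite[\S2.3]{CM}. By Cauchy's formula,
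\[
F(z)=\frac1{2\pi i}\int_{\partial\Omega}\Bigl(\sum_\g\frac{\g'(z)^s}{\zeta-\g z}\,\pi(\g)^{-1}\Bigr)F(\zeta)\,d\zeta.
\]
Applying \eqref{eq:prime} to the adjoint of the operator in parentheses, we find
\[
\sup_\Omega\|F\|\ll e^{O(|\Im s|)}\,T^{2\delta(1-\theta)-2\Re s}\sup_\Omega\|F\|.
\]
Suppose that $\delta(1/12-\theta)\le\e/2$ and $\Re s\ge11\delta/12+\e$. Then the power of $T$ is at most $T^{-\e}$, and $T$ is a fixed power of $Q$. For $|\Im s|\le\eta\log p$ with $\eta$ small and $p$ large, this forces $F=0$.
\end{proof}

\section{The mean value bound: escape from hypersurfaces}\label{sec:zero}

A \emph{hypersurface of degree at most $D$} will mean the zero set in $\SL_2(\C)$ of a polynomial of degree at most $D$ in the matrix entries that does not vanish identically on $\SL_2(\C)$. It may be empty. This section proves the following estimate.

\begin{prop}\label{prop:zero}
Let $\mu=\nu_1*\dots*\nu_n$ and $\lambda$ be as in Theorem \ref{thm:mean}, and let $q,D\ge1$. For each $\xi$ in a set $S\subset G_q$, let $Z_\xi$ be a hypersurface of degree at most $D$. Then
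\[
\Bigl(\sum_{\xi\in S}\mu\{\g\in Z_\xi:\g\equiv\xi\bmod q\}\Bigr)^4\ll_n|S|\,D^3\lambda^{2(n-2)}.
\]
\end{prop}

\subsection{Subvarieties and peaks}
The group $\SL_2(\Z)$ acts on $G_q\times\SL_2(\C)$ by left translation in both factors. A \emph{subvariety} will mean a set $\{\xi\}\times W$ with $W\subset\SL_2(\C)$ closed and irreducible. Its degree is that of $W\subset\C^4$, and the action preserves degrees. Let $\mathcal W_k$ be the set of subvarieties of dimension $k$.

Let $k\le2$. The stabilizer of an element of $\mathcal W_k$ lies in an algebraic subgroup of $\SL_2(\C)$ of dimension at most $2$, so it is virtually solvable and hence amenable. Therefore $\ell^2(\mathcal W_k)$ is weakly contained in the regular representation of $\SL_2(\Z)$ \cite[Appendices F and G]{BHV}. For a finitely supported measure $\nu$ and $h\in\ell^2(\mathcal W_k)$, this gives
\begin{equation}\label{eq:kesten}
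\sum_{W\in\mathcal W_k}\Bigl|\sum_u\nu(u)h(uW)\Bigr|^2\le\|\nu\|_\op^2\sum_{W\in\mathcal W_k}|h(W)|^2.
\end{equation}

Let $\mathcal Z$ be the family of sets $\bigcup_{\xi\in G_q}\{\xi\}\times Z_\xi$, where each $Z_\xi$ is a hypersurface of degree at most $D$. Let $\mathcal F$ be the family of functions on subvarieties given by finite convex combinations
\[
f(W)=\sum_it_i\,\one\{W\subset Z^i\},\qquad Z^i\in\mathcal Z.
\]
Such an $f$ vanishes on $\mathcal W_3$. We call a subvariety $W$ of dimension at most $2$ a \emph{peak} of $f$ if
\[
f(V)<\tfrac12f(W)\qquad\text{for every subvariety }V\supsetneq W.
\]
Let $\mathcal P_k(f)$ be the set of peaks of dimension $k$. Every surface on which $f$ is positive is a peak. So by passing at most twice to a larger subvariety we see that
\begin{equation}\label{eq:cover}
\text{if $f(W)>0$, then $W$ lies in a peak $V$ with $f(V)\ge f(W)/4$.}
\end{equation}

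The next lemma is an elementary relative of Demailly's self-intersection inequality \cite{DEMAILLY}.

\begin{lem}\label{lem:bezout}
Let $f\in\mathcal F$, $k\le2$, and $V\in\mathcal W_l$ with $k\le l\le3$. Then
\[
\sum_{W\in\mathcal P_k(f),\ W\subset V}\deg W\cdot f(W)^{l-k}\le(2D)^{l-k}\deg V.
\]
\end{lem}

\begin{proof}
We use induction on $l$, the case $l=k$ being trivial. Let $l>k$. If $V\not\subset Z^i$, then the components $V'$ of $V\cap Z^i$ have dimension $l-1$, and by B\'ezout's theorem their degrees have sum at most $D\deg V$. A peak $W\subsetneq V$ satisfies
\[
f(W)\le2\bigl(f(W)-f(V)\bigr)\le2\sum_{i:\,V\not\subset Z^i}t_i\sum_{V'}\one\{W\subset V'\}.
\]
Multiply by $\deg W\cdot f(W)^{l-1-k}$, sum over $W$, and apply the induction hypothesis to each $V'$.
\end{proof}

Since $f$ takes finitely many values, the case $l=3$ shows that it has finitely many peaks.

\subsection{Decay of energy}
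For $f\in\mathcal F$ and $k=0,1,2$, define
\[
e_k(f):=D^k\sum_{W\in\mathcal P_k(f)}\deg W\cdot f(W)^{4-k}.
\]

\begin{lem}\label{lem:step}
Let $f\in\mathcal F$, and let $\nu$ be a finitely supported probability measure with $\|\nu\|_\op\le\lambda$. Then $g(W)=\sum_u\nu(u)f(uW)$ belongs to $\mathcal F$, and
\[
e_k(g)\ll\lambda^2e_k(f)+\sum_{k<l\le2}e_l(f)
\]
with an absolute implied constant.
\end{lem}

\begin{proof}
The family $\mathcal Z$ is invariant under translation, so $g\in\mathcal F$. Let $\phi_l(W)$ be the largest value of $f(V)$ over the peaks $V\in\mathcal P_l(f)$ containing $W$, or $0$ if there are none. By \eqref{eq:cover} we have $f\le4\sum_{l=k}^2\phi_l$ on $\mathcal W_k$. Hence every $W\in\mathcal P_k(g)$ satisfies
\begin{equation}\label{eq:type}
g(W)\le12\sum_u\nu(u)\phi_l(uW)
\end{equation}
for some $l$ with $k\le l\le2$. We bound the contribution of each $l$ to $e_k(g)$.

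Suppose that \eqref{eq:type} holds with $l=k$. The function $h(W)=(\deg W)^{1/2}\phi_k(W)^{(4-k)/2}$ on $\mathcal W_k$ satisfies $D^k\sum h^2=e_k(f)$. As $(4-k)/2\ge1$, Jensen's inequality gives
\[
\deg W\cdot g(W)^{4-k}\ll\Bigl(\sum_u\nu(u)h(uW)\Bigr)^2.
\]
By \eqref{eq:kesten}, these peaks contribute $O(\lambda^2e_k(f))$.

Suppose that \eqref{eq:type} holds with $l>k$. Jensen's inequality with exponent $4-l$ gives
\[
g(W)^{4-k}\ll g(W)^{l-k}\sum_u\nu(u)\sum_{V\in\mathcal P_l(f)}f(V)^{4-l}\,\one\{W\subset u^{-1}V\}.
\]
Multiply by $D^k\deg W$ and sum over $W$, applying Lemma \ref{lem:bezout} to $g$ and $u^{-1}V$. The contribution is
\[
\ll D^k\sum_{V\in\mathcal P_l(f)}f(V)^{4-l}D^{l-k}\deg V=e_l(f).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:zero}]
Put $\mathbf e=e_2+\lambda^2e_1+\lambda^4e_0$. Since $\lambda\le1$, Lemma \ref{lem:step} implies $\mathbf e(g)\ll\lambda^2\mathbf e(f)$.

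Let $Z=\bigcup_{\xi\in S}\{\xi\}\times Z_\xi$ and $f_0(W)=\one\{W\subset Z\}$. The peaks of $f_0$ are the components of $Z$. They are surfaces of total degree at most $2D|S|$, so $\mathbf e(f_0)\le2|S|D^3$. Define $f_i(W)=\sum_u\nu_i(u)f_{i-1}(uW)$ for $1\le i\le n$. Then
\[
\mathbf e(f_n)\ll_n\lambda^{2n}|S|D^3.
\]
The sum in the proposition is the value of $f_n$ at the point $o=(e,e)$. If it is positive, \eqref{eq:cover} provides a peak $V$, of some dimension $k$, with $f_n(o)\le4f_n(V)$. Since $f_n\le1$,
\[
f_n(o)^4\le256\,f_n(V)^{4-k}\le256\,e_k(f_n)\le256\,\lambda^{-4}\mathbf e(f_n).\qedhere
\]
\end{proof}

\section{The mean value bound: the larger sieve}\label{sec:sieve}

\subsection{An auxiliary polynomial}

\begin{lem}\label{lem:sieve}
Let $0<s\le1/3$, $P\ge2$ and $R\ge1$. Let $\mu$ be a measure on $\SL_2(\Z)\cap B_R$ of total mass $|\mu|\le1$. There are an integer $1\le D\le4P$ and a hypersurface $Z$ of degree at most $D$ such that
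\[
\sum_{p\le P}E_\mu(p)\log p\le15\log(4R)\,|\mu|^{4/3}+O_s\Bigl(\frac PD\,\mu(Z)^{4/3-s}\Bigr).
\]
\end{lem}

\begin{proof}
We may assume $\mu\neq0$. Push $\mu$ forward to $\Z^3$ by keeping three of the four matrix entries. This can only merge residue classes, which increases the left side. Also, a nonzero polynomial in these three entries does not vanish identically on $\SL_2(\C)$. So it suffices to prove the analogous statement for a measure $\mu$ on $\Z^3\cap[-R,R]^3$.

For a subset $Y$ of the support $X$ of $\mu$, put
\[
\mathcal S(Y)=\sum_{p\le P}\log p\sum_{\xi\in(\Z/p\Z)^3}\mu(Y\cap\xi)^{4/3}.
\]
Choose a nonempty $Y$ that maximizes $\mathcal S(Y)\mu(Y)^{-s}$, and set
\[
w_{p,\xi}=\frac{\mu(Y\cap\xi)}{\mu(Y)},\qquad K=\frac{\mathcal S(Y)}{\mu(Y)^{4/3}}=\sum_{p\le P}\log p\sum_\xi w_{p,\xi}^{4/3}.
\]
Then $K\le\sum_{p\le P}\log p\le2P$, and by maximality
\begin{equation}\label{eq:max}
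\mathcal S(X)\le K\,|\mu|^s\mu(Y)^{4/3-s}.
\end{equation}
If $K\le15\log(4R)$ we are done, with $Z$ empty. Assume from now on that $K>15\log(4R)$, and put
\[
D=\lceil64P/K\rceil,\qquad m_{p,\xi}=\bigl\lfloor\tfrac14Dw_{p,\xi}^{1/3}\bigr\rfloor.
\]
Thus $64P\le DK\le66P$ and $D\le4P$.

The integer polynomials $F$ of degree at most $D$ in three variables form a lattice of rank $J=\binom{D+3}3$, and $D^3/6\le J\le4^D$. For each pair $(p,\xi)$ fix a representative $x_\xi\in\Z^3$, and write $m=m_{p,\xi}$. We require that the coefficients of all monomials of degree less than $m$ in $F(x_\xi+y)$ be divisible by $p^m$. There are at most $m^3$ such coefficients. The requirement ensures that $p^m\mid F(x)$ for all $x\in\xi$.

Together, these conditions define a sublattice of index $I$ with
\[
\log I\le\sum_{p,\xi}m_{p,\xi}^4\log p\le D^4K/256.
\]
By the pigeonhole principle, the sublattice contains some $F\ne0$ whose coefficients have absolute value at most $I^{1/J}\le\exp(3DK/128)$. For $x\in X$ we then have
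\begin{equation}\label{eq:upper}
|F(x)|\le(4R)^D\exp(3DK/128)<\exp(3DK/32),
\end{equation}
because $1/15<9/128$. Let $Z$ be the zero set of $F$.

Write $w_{p,x}$ and $m_{p,x}$ for the values at the class of $x$. Put
\[
h(x)=\sum_{p\le P}w_{p,x}^{1/3}\log p,\qquad Y'=\{x\in Y:h(x)\ge K/2\}.
\]
For $x\in Y'$, the integer $F(x)$ is divisible by $\prod_pp^{m_{p,x}}$, and
\[
\sum_{p\le P}m_{p,x}\log p\ge\frac{DK}8-2P\ge\frac{3DK}{32}.
\]
Comparing with \eqref{eq:upper}, we see that $Y'\subset Z$.

It remains to show that $Y'$ is a fixed proportion of $Y$. The $\mu$-average of $h$ over $Y$ is $K$, so $\int_{Y'}h\,d\mu\ge K\mu(Y)/2$. Multiplying by $\mu(Y)^{1/3}$ and using H\"older's inequality, we get
\[
\tfrac12\mathcal S(Y)\le\sum_{p\le P}\log p\sum_\xi\mu(Y'\cap\xi)\,\mu(Y\cap\xi)^{1/3}\le\mathcal S(Y')^{3/4}\mathcal S(Y)^{1/4}.
\]
Hence $\mathcal S(Y')\ge\mathcal S(Y)/4$. The maximality of $Y$ now gives $\mu(Y)\le4^{1/s}\mu(Y')\le4^{1/s}\mu(Z)$. Insert this and $K\le66P/D$ into \eqref{eq:max}.
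\end{proof}

\subsection{Proof of Theorem \ref{thm:mean}}
We add one prime factor to the modulus at a time. Let $s\in(0,1/3]$ be small, and put $\Theta=\lambda^{2(n-2)/3}$. Implied constants may depend on $n$ and $s$.

Let $q\le Q/2$ and $P=Q/q$. For $\xi\in G_q$, let $\mu^\xi$ be the restriction of $\mu$ to the class $\xi$. Apply Lemma \ref{lem:sieve} to $\mu^\xi$ to get $D_\xi$ and $Z_\xi$, and put $z_\xi=\mu^\xi(Z_\xi)$. For $p\nmid q$ we have $E_\mu(qp)=\sum_\xi E_{\mu^\xi}(p)$ by the Chinese remainder theorem. Hence
\begin{equation}\label{eq:fibres}
\sum_{p\le P,\ p\nmid q}E_\mu(qp)\log p\le15\log(4R)\,E_\mu(q)+O\Bigl(P\sum_\xi\frac{z_\xi^{4/3-s}}{D_\xi}\Bigr).
\end{equation}

Let $D$ be a power of $2$. Arrange the $z_\xi$ with $D/2<D_\xi\le D$ in decreasing order as $z_1\ge z_2\ge\cdots$. Proposition \ref{prop:zero}, applied to the first $j$ of these classes, gives $(jz_j)^4\ll jD^3\Theta^3$, that is,
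\[
z_j^{4/3}\ll D\Theta/j.
\]
Summing over $j\le Q^3$ and over the $O(\log 2Q)$ values of $D$, we obtain
\[
\sum_\xi z_\xi^{4/3}/D_\xi\ll\Theta\log^2(2Q).
\]
For $0\le z\le1$ we have $z^{4/3-s}\le Q^{-4}+Q^{4s}z^{4/3}$. So the error term in \eqref{eq:fibres} is
\[
O\bigl(q^{-1}Q^{5s}(1+Q\Theta)\bigr).
\]

Let $M_r$ be the sum of $E_\mu(q)$ over the square-free $q\le Q$ with exactly $r$ prime factors, so that $M_0=1$. Sum \eqref{eq:fibres} over the square-free $q\le Q/2$ with $r-1$ prime factors. Each term of $M_r$ appears $r$ times on the left, with weight at least $\log2$ each time. Therefore
\[
M_r\le\frac LrM_{r-1}+U,\qquad\text{where }L=22\log(4R),\quad 1\le U\ll Q^{6s}(1+Q\Theta).
\]
Iterating this inequality gives
\[
M_r\le U\sum_{j=0}^r\frac{L^j(r-j)!}{r!}\le U\sum_{j=0}^r\frac{L^j}{j!}\le Us^{-r}e^{sL}.
\]
An integer up to $Q$ has $o(\log Q)$ distinct prime factors, so the sum of $s^{-r}$ over the values of $r$ that occur is $O(Q^s)$. We conclude that
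\[
\sideset{}{^\flat}\sum_{q\le Q}E_\mu(q)=\sum_rM_r\ll Q^{7s}R^{22s}(1+Q\Theta).
\]
Taking $s\le\e/22$ proves Theorem \ref{thm:mean}, and with it Theorems \ref{thm:main}, \ref{thm:explicit}, \ref{thm:gap} and \ref{thm:elaborate}. \qed

\end{document}
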